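\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fk}{\mathfrak k}
\nc{\ft}{\mathfrak t}\nc{\fn}{\mathfrak n}\nc{\fl}{\mathfrak l}
\nc{\fgl}{\mathfrak{gl}}\nc{\osp}{\mathfrak{osp}}
\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}\nc{\cU}{\mathcal U}
\nc{\cX}{\mathcal X}\nc{\cF}{\mathcal F}\nc{\CO}{\mathcal O}
\nc{\CC}{\mathbb C}\nc{\RR}{\mathbb R}\nc{\ZZ}{\mathbb Z}
\nc{\Ker}{\operatorname{Ker}}\nc{\im}{\operatorname{Im}}
\nc{\End}{\operatorname{End}}\nc{\Hom}{\operatorname{Hom}}
\nc{\Ind}{\operatorname{Ind}}\nc{\gr}{\operatorname{gr}}
\nc{\id}{\operatorname{id}}\nc{\Ad}{\operatorname{Ad}}
\nc{\diag}{\operatorname{diag}}\nc{\ol}{\overline}
\newenvironment{thm}{{\bf Theorem.\ }\em}{\par}
\newenvironment{prop}{{\bf Proposition.\ }\em}{\par}
\newenvironment{lem}{{\bf Lemma.\ }\em}{\par}
\newenvironment{cor}{{\bf Corollary.\ }\em}{\par}

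\begin{document}
\setcounter{section}{-1}

\title[Complete reducibility]{Complete reducibility and the Casimir
operator for Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weyl's theorem on complete reducibility fails for Lie superalgebras.
We prove that for a tensor product of irreducible modules the only
obstruction is the nilpotent part of the Casimir operator: the factors of
its monodromy filtration are completely reducible. This holds for highest
weight modules over all symmetrizable contragredient Lie superalgebras, and
for Harish-Chandra modules over most real forms of the basic Lie superalgebras.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $\fg$ be a contragredient Lie superalgebra with a symmetrizable Cartan
matrix. The main examples are $\fgl(m|n)$, $\osp(m|2n)$, $D(2,1,a)$, $F(4)$,
$G(3)$ (see~\cite{K1}) and the symmetrizable Kac--Moody superalgebras.
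Such an algebra has a quadratic Casimir operator $C$.

For a semisimple Lie algebra this operator yields two theorems of H.~Weyl:
the character formula and the complete reducibility of finite-dimensional
modules. In the presence of isotropic roots both theorems fail.
The first one now has substitutes. These are the formulas of V.~Kac and
M.~Wakimoto~\cite{KW}, established for the trivial module in~\cite{G} and for
many other modules in~\cite{GK}, and the algorithms of Kazhdan--Lusztig type
\cite{S2},\cite{Br},\cite{CLW},\cite{BW}.
Much less is known about the second one. A tensor product of irreducible
finite-dimensional modules need not be completely reducible. Its structure
has been studied in small rank~\cite{GQS}, in the case when one factor is the
natural $\fgl(m|n)$-module~\cite{BS},\cite{BLW}, and modulo the summands of
superdimension zero~\cite{HW}. In this paper we give a substitute for the
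second theorem, which is valid for all $\fg$.

Let $X$ be a $\fg$-module on which $C$ acts locally finitely, and let $N$ be
the locally nilpotent part of $C$. The {\em monodromy filtration} of $X$
consists of the submodules
\begin{equation}\label{defW}
W_jX:=\sum_{a,b\geq 0,\ a-b\leq j}\Ker N^{a+1}\cap\im N^b,\qquad j\in\ZZ.
\end{equation}
Set $\gr X:=\bigoplus_j W_jX/W_{j-1}X$. We consider two classes of modules,
and in both cases we call these modules {\em admissible}.

(O) The algebra $\fg$ is arbitrary and the modules lie in the category $\CO$.

(HC) The algebra $\fg$ is finite-dimensional and $\fg_{\ol 0}$ is reductive.
We are given an automorphism $\theta$ of finite order, which preserves the
invariant form and the triangular decomposition, such that
$\fk:=\fg^{\theta}$ lies in $\fg_{\ol 0}$. The modules are direct sums, with
finite multiplicities, of finite-dimensional irreducible $\fk$-modules.

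\medskip
\begin{thm}
Let $L_1,\ldots,L_p$ be irreducible admissible $\fg$-modules such that
$Y:=L_1\otimes\ldots\otimes L_p$ is admissible. Then the $\fg$-module
$\gr Y$ is completely reducible.
\end{thm}
\medskip

In the case (O) the module $Y$ is always admissible. Thus the theorem applies
to arbitrary irreducible highest weight modules; this includes the
finite-dimensional modules, and the modules of any level over affine
superalgebras. In the case (HC) the module $Y$ is admissible if, for instance,
at most one factor is infinite-dimensional. This case covers the Harish-Chandra
modules over the real forms listed in~\ref{real}.

As a consequence, {\em $Y$ is completely reducible if and only if $C$ is
diagonalizable on $Y$}. In general the Jordan blocks of $C$ determine the Loewy
length of $Y$ up to a factor of two. There is a similar result for the
restriction of an irreducible highest weight module to a Levi subalgebra,
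see Section~\ref{sectcor}.

The theorem is not elementary even for a semisimple Lie algebra. For a
translation out of a wall it is the complete reducibility of D.~Vogan's module
$U_{\alpha}(L)$, see~\ref{liecase}. This property is equivalent to the
Kazhdan--Lusztig conjecture~\cite{V1} and underlies the computation of the
irreducible characters of real reductive groups~\cite{V2}. So the theorem
extends Vogan's form of the Kazhdan--Lusztig conjecture to Lie superalgebras.
To our knowledge it is new already for finite-dimensional modules, and also
for Lie algebras when two of the factors are infinite-dimensional. For some
supergroups one may expect another approach to the finite-dimensional case
through the geometric equivalences of~\cite{BFT},\cite{TY}.

Our proof uses neither flag varieties nor a case-by-case analysis. Its one deep
ingredient is the conjecture of M.~Kashiwara on nearby cycles of semisimple
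perverse sheaves, which is now a theorem, see~\ref{kash}. It plays the role
which Gabber's theorem plays in~\cite{BB}. We apply it to the cyclotomic
Knizhnik--Zamolodchikov (KZ) connection of~\cite{E}, with
$L_1,\ldots,L_p$ placed at $p$ colliding points and with auxiliary modules
placed at many other points. (Nearby cycles of KZ connections for
finite-dimensional modules over simple Lie algebras were studied
in~\cite{BFM}.) The main work is to choose the auxiliary modules in such a way
that the connection sees the irreducibility of each $L_l$ before the collision,
and sees the diagonal action of $\fg$ after the collision.

Two things are not done here. A few real forms, such as $\fgl(m|n,\RR)$ with
$mn$ odd, do not satisfy the assumptions (HC). Also, we do not extract from the
theorem an algorithm for the characters of Harish-Chandra modules.

\section{The filtration $W$}
The base field is $\CC$. In this section we recall the properties
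of~(\ref{defW}) and look at two examples, which are not used in the proof.

\subsection{}\label{propW}
Formula~(\ref{defW}) makes sense for any locally nilpotent operator $N$.
A Jordan block of size $a+1$ contributes one dimension to $W_j/W_{j-1}$ for
$j=a,a-2,\ldots,-a$. One has $NW_j\subset W_{j-2}$. The filtration is preserved
by the operators commuting with $N$, and it is compatible with direct sums.
In particular, $\gr(eX)=e\gr X$ for an idempotent $e$ commuting with $N$.

An admissible module is a direct sum of finite-dimensional $C$-stable
subspaces: the weight spaces in the case (O) and the $\fk$-isotypic components
in the case (HC). Hence $N$ is defined, and $\gr X$ is admissible.

\subsection{Case $\fgl(1|1)$}
Let $V$ be the natural module. The module $V\otimes V^*$ is indecomposable with
trivial top and trivial socle, and $C=N$ maps the top onto the socle. The
middle factor $\Ker N/\im N$ is a direct sum of two one-dimensional modules.
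On the other hand, $C$ acts by zero on the Verma module $M(0)$, which is not
completely reducible. So the theorem does not extend to arbitrary modules.

\subsection{Lie algebra case}\label{liecase}
Let $\fg$ be a semisimple Lie algebra and let $L$ be an irreducible admissible
module with a regular integral central character. Let $\psi,\varphi$ be the
translations onto and out of the wall of a simple root $\alpha$, and assume
that $\psi L\not=0$. Then $\psi L$ is irreducible, and $\varphi\psi L$ is a
direct summand of $V\otimes\psi L$ for an irreducible finite-dimensional $V$.
On this summand $N$ is a non-zero multiple of the composition of the adjunction
maps $\varphi\psi L\to L\to\varphi\psi L$. The three factors of $W$ are
$L$, $U_{\alpha}(L)$, $L$.

\section{Notation}
\subsection{The algebra $\fg$}\label{notat}
Let $\fh$ be a finite-dimensional space with a non-degenerate symmetric form
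$(-,-)$, and let $h_{\lambda}\in\fh$ correspond to $\lambda\in\fh^*$. Let
$\alpha_i\in\fh^*$, $i\in I$, be linearly independent, each of them being
declared even or odd. The superalgebra $\fg=\fn_-\oplus\fh\oplus\fn_+$ is
generated by the abelian subalgebra $\fh$ and the elements $e_i,f_i$ of weights
$\pm\alpha_i$, with $[e_i,f_j]=\delta_{ij}h_{\alpha_i}$, and has no non-zero
ideals meeting $\fh$ trivially. The form extends to an even non-degenerate
invariant form on $\fg$. Let $\Omega$ be the corresponding invariant element
of (a completion of) $\fg\otimes\fg$. On a tensor product one has
\begin{equation}\label{casimir}
C=\sum_a C_a+2\sum_{a<b}\Omega_{ab},
\end{equation}
where the subscripts indicate the factors on which an operator acts.

In the case (O) we put $\theta:=\id$ and $\fk:=\fg$. Let $r$ be the order of
$\theta$ and set $\ft:=\fh^{\theta}$. The form is non-degenerate on $\fk$ and
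on $\ft$. Denote by $\Omega^{\fk},C^{\fk}$ the analogues of $\Omega,C$ for
$\fk$; then
\begin{equation}\label{average}
\sum_{n\in\ZZ/r}(\theta^n\otimes 1)\Omega=r\,\Omega^{\fk}.
\end{equation}

The automorphism $\theta$ permutes the simple roots. Let $I_0\subset I$ be a set
of representatives of the orbits. The restrictions
$\ol{\alpha}_i:=\alpha_i|_{\ft}$, $i\in I_0$, are linearly independent; let $Q$
be the lattice spanned by them. No root vanishes on $\ft$, so $\ft$ is a Cartan
subalgebra of $\fk$. We use the triangular decomposition of $\fk$ induced from
$\fg$. Unless stated otherwise, weights are taken with respect to $\ft$.

\subsubsection{}\label{parity}
The parity of roots defines a homomorphism $Q\to\ZZ/2$. Hence the weights of
$L_l$ lie in one coset of $Q$, and the parity of a weight vector is determined
by its weight. The same is true for $Y$. So for subquotients of $Y$ there is no
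difference between graded and non-graded submodules or homomorphisms.
The module $Y$ is irreducible over $\fg^{\oplus p}$, and its
$\fg^{\oplus p}$-endomorphisms are scalars.

\subsubsection{}\label{Vj}
Fix finitely many irreducible highest weight modules $V_j$, $j\in J'$, whose
highest weights $\Lambda_j$ span $\fh^*$. In the case (HC) we take them
finite-dimensional. This is possible: if $\lambda$ is dominant integral for
$\fg_{\ol 0}$ and $2\rho_1$ is the sum of the positive odd roots, then
$\lambda+2\rho_1$ is the maximal $\fh$-weight of the finite-dimensional module
$\Ind_{\fg_{\ol 0}}^{\fg}L_{\fg_{\ol 0}}(\lambda)$.

Set $E':=\bigotimes_{j\in J'}V_j$ and $\Lambda:=\sum_j\Lambda_j|_{\ft}$. The
weight space $E'_{\Lambda}$ is one-dimensional. Fix $\xi\in\ft^*$ such that
$(\xi,\beta)\not=(\xi,\beta')$ for distinct weights $\beta,\beta'$ of $E'$.
In the case (HC) we take $\xi$ to be regular dominant integral for $\fk$.

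\subsection{Real forms}\label{real}
The assumptions (HC) hold for a real form if the Cartan involution of its even
part extends to an automorphism $\theta$ of finite order, which preserves the
form and fixes no non-zero odd vector, and if the centralizer in $\fg$ of a
Cartan subalgebra $\ft$ of $\fk$ is even. Indeed, in this case a generic element
of $\ft$ defines a $\theta$-stable triangular decomposition. Here are the
classical examples.
$$\begin{tabular}{|l|l|}
\hline
real form & $\theta$\\
\hline
$\mathfrak u(a,b|c,d)$ & $\Ad\diag(1_a,-1_b\,|\,i_c,-i_d)$\\
$\osp(a,b|2n,\RR)$ & $\Ad\diag(1_a,-1_b\,|\,i_n,-i_n)$\\
$\osp^*(2m|2a,2b)$ & $\Ad\diag(i_m,-i_m\,|\,1_{2a},-1_{2b})$\\
$\fgl(m|n,\RR)$, $mn$ even & minus supertransposition\\
$\mathfrak u^*(2m|2n)$ & its symplectic analogue\\
a complex algebra viewed as real & $(x,y)\mapsto((-1)^{p(y)}y,x)$\\
\hline
\end{tabular}$$
The real forms of $D(2,1,a)$, $F(4)$, $G(3)$ which have a compact Cartan
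subalgebra are covered as well, see~\cite{S1}.

\subsection{Truncations}\label{trunc}
In the case (HC) let $C^+$ be the Casimir element of $[\fk,\fk]$ for its Killing
form. Unlike $C^{\fk}$, it has eigenvalue at most $c$ on only finitely many
irreducible finite-dimensional $[\fk,\fk]$-modules, for each $c$.
In the case (O) put $C^+:=0$. For an admissible $X$ and $c\geq 0$ let $X^c$ be
the sum of the eigenspaces of $C^+$ with eigenvalues at most $c$. The weight
spaces $X^c_{\mu}$ are finite-dimensional.

A {\em truncation} is an operator $\pi=\sum_{\mu\in F}\pi_{\mu}$, where
$F\subset\ft^*$ is finite, $c$ is fixed, and $\pi_{\mu}$ is the natural
projection onto $X^c_{\mu}$. The operators $\pi_{\mu}$ commute with
homomorphisms. Let $U_{\pi}$ be the algebra of operators generated by
$\pi_{\mu'}u\pi_{\mu}$, where $u\in\cU(\fg)$ and $\mu,\mu'\in F$.

\subsubsection{}\label{lemtrunc}
\begin{lem}
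Let $X$ be an admissible module, viewed as a non-graded $\cU(\fg)$-module.

(i) $X$ has a finite filtration whose factors are irreducible or annihilated by
$\pi$. If $X$ is irreducible and $\pi X\not=0$, then $\pi X$ is an irreducible
$U_{\pi}$-module, which determines $X$.

(ii) If $\pi X$ is a completely reducible $U_{\pi}$-module for each $\pi$, then
$X$ is completely reducible.
\end{lem}
\begin{proof}
For a $U_{\pi}$-submodule $S\subset\pi X$ one has $\pi(\cU(\fg)S)=S$. Let $S$ be
irreducible and set $X':=\cU(\fg)S$. Each proper submodule of $X'$ is
annihilated by $\pi$. Hence so is the sum $X''$ of these submodules, and
$X'/X''$ is irreducible. Induction on $\dim\pi X$ gives the filtration. If $X$ is
irreducible, then $X=X'$ and $\pi X=S$. If $X_1,X_2$ are irreducible and
$\pi X_1\cong\pi X_2\not=0$, then the graph of this isomorphism generates a
proper submodule of $X_1\oplus X_2$ which projects onto both summands, so
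$X_1\cong X_2$. This gives (i).

In (ii) the module $X$ is the sum of the submodules $X'$ for various $\pi,S$, so
it suffices to show that $X''=0$. Otherwise take a larger truncation $\pi'$ with
$\pi'X''\not=0$, and take a $U_{\pi'}$-complement to $\pi'X''$ in $\pi'X'$. Since
$\pi X''=0$, this complement contains $S$. But $S$ generates $\pi'X'$,
a contradiction.
\end{proof}

\section{Outline of the proof}
\subsection{The spaces $H_s(X)$}\label{Hs}
Let $E''$ be a tensor product of further copies of the modules $V_j$, and let
$\Gamma$ be the finite group of permutations of its identical factors. Set
$E:=E'\otimes E''$ and let $J\supset J'$ index the factors of $E$. Take
$\nu\in\ft^*$. The data $E'',\nu$ will be chosen in~\ref{choice}.

For a positive integer $s$ let $\tau_s$ be the following $\fk$-module with a
highest vector $v_s$ of weight $s\xi$: the Verma module in the case (O), and the
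irreducible finite-dimensional module in the case (HC). For an admissible $X$
consider the weight space of coinvariants
$$H_s(X):=H_0(\fk\cap\fn_-,\ \tau_s\otimes X\otimes E)_{s\xi+\nu}.$$
The map $y\mapsto v_s\otimes y$ gives a surjection
$(X\otimes E)_{\nu}\to H_s(X)$. In the case (O) it is bijective. In the case (HC)
the space $H_s(X)$ is the multiplicity space of a $\fk$-type in
$\tau_s\otimes X\otimes E$. In both cases $H_s$ is an exact functor with
finite-dimensional values. For each $c$ we have
\begin{equation}\label{ident}
(X^c\otimes E)_{\nu}\ \overset{\sim}{\longrightarrow}\ H_s(X^c)
\quad\text{ for all large } s.
\end{equation}
Indeed, in the case (HC) the defining relations of $\tau_s$ are
$x_{-\alpha}^{s\langle\xi,\alpha^{\vee}\rangle+1}v_s=0$ for the simple roots
$\alpha$ of $\fk$, and for large $s$ these powers of the root vectors
$x_{-\alpha}$ annihilate $X^c\otimes E$.

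\subsection{The algebras $\cA_s$ and $\cB$}\label{AB}
Suppose that $X$ is presented as a tensor product. Let the indices $a\not=b$ run
through the factors of $X$ and of $E$, and let the index $0$ refer to $\tau_s$.
The operators
\begin{equation}\label{residues}
A_a:=r\bigl(\Omega^{\fk}_{0a}+\tfrac12C^{\fk}_a\bigr),\qquad
A^n_{ab}:=\bigl((\theta^n\otimes 1)\Omega\bigr)_{ab},\quad n\in\ZZ/r,
\end{equation}
commute with $\fk$, so they act on $H_s(X)$. The group $\Gamma$ acts on $H_s(X)$
too, and permutes these operators by conjugation.

Let $\cA_s\subset\End H_s(Y)$ be generated by $\Gamma$ and the
operators~(\ref{residues}) for $Y=L_1\otimes\ldots\otimes L_p$.

We can also view any $X$ as a single factor, with the index $*$. Let $\cB$ be the
free algebra on the symbols of the corresponding operators~(\ref{residues}) and
of the elements of $\Gamma$. It acts on $H_s(X)$ functorially in $X$.
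On $H_s(Y)$ one has, by~(\ref{average}),
\begin{equation}\label{fusion}
A^n_{*j}=\sum_{l}A^n_{lj},\qquad
A_*=\sum_lA_l+\sum_{l<l'}\sum_nA^n_{ll'},
\end{equation}
where $j\in J$ and $1\leq l,l'\leq p$. So $\cB$ acts on $H_s(Y)$ through $\cA_s$.
By~(\ref{casimir}), $N$ acts on $H_s(Y)$ as the nilpotent part of
$2\sum_{l<l'}A^0_{ll'}$. Thus $N\in\cA_s$, and $N$ commutes with $\cB$.
By exactness, $\gr H_s(Y)=H_s(\gr Y)$ as $\cB$-modules.

\subsection{Main steps}\label{steps}
Fix a truncation $\pi$ and set $G:=\gr Y$. Take a filtration of $G$ as in
Lemma~\ref{lemtrunc}. Let $X_1,\ldots,X_k$ be its pairwise non-isomorphic factors
which are not annihilated by $\pi$, and let $m_1,\ldots,m_k$ be their
multiplicities. Set $\cX:=\{Y,G,X_1,\ldots,X_k\}$. We prove the following
statements.

(i) If $S$ is an irreducible $\cA_s$-subquotient of $H_s(Y)$, then $\gr S$ is a
completely reducible $\cB$-module.

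For suitable $E'',\nu$ and all large $s$ there are elements $e_s\in\cB$, which
act as idempotents on $H_s(X)$, and linear isomorphisms $e_sH_s(X)\cong\pi X$
for all $X\in\cX$, such that:

(ii) each linear operator on $\pi Y$ is a limit, as $s\to\infty$, of elements of
$e_s\cA_se_s$;

(iii) each element of $U_{\pi}$ is a limit of elements of $e_s\cB e_s$,
simultaneously on all the spaces $\pi X$, $X\in\cX$.

\subsection{Why (i)--(iii) imply the theorem}
Linear independence is an open condition. So (ii) shows that
$e_s\cA_se_s=\End e_sH_s(Y)$ for large $s$. We may assume that $\pi Y\not=0$.
Then $H_s(Y)$ has an irreducible $\cA_s$-subquotient $S$ such that
$e_sS\cong e_sH_s(Y)$ over $e_s\cA_se_s$. By~\ref{propW} and~\ref{AB} we have
isomorphisms of $e_s\cB e_s$-modules
$$e_s\gr S=\gr(e_sS)\cong\gr(e_sH_s(Y))=e_sH_s(G).$$
By (i), this module is completely reducible. The filtration of $G$ shows that
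it has $e_sH_s(X_i)^{\oplus m_i}$ as a direct summand. Therefore
$$\dim\Hom_{e_s\cB e_s}\bigl(e_sH_s(G),e_sH_s(X_i)\bigr)\geq m_i.$$
The dimension of the space of solutions of a finite homogeneous linear system
cannot drop when we pass to a limit. Applying (iii) to a basis of the image of
$U_{\pi}$ in $\End(\pi G\oplus\pi X_i)$, we get
$$\dim\Hom_{U_{\pi}}(\pi G,\pi X_i)\geq m_i.$$
By Lemma~\ref{lemtrunc} (i), the modules $\pi X_i$ are irreducible and pairwise
non-isomorphic, and $\pi G$ has length $\sum m_i$. So $\pi G$ coincides with its
maximal completely reducible quotient. Since $\pi$ is arbitrary, the theorem
follows from Lemma~\ref{lemtrunc} (ii).

\section{Step (i)}
\subsection{Nearby cycles}\label{kash}
The following statement is a part of Kashiwara's conjecture~\cite{Ka}. It was
proven by T.~Mochizuki~\cite{M}, building on the work of C.~Sabbah~\cite{Sa}.
Another proof is obtained by combining~\cite{Dr} with~\cite{BK} or~\cite{Ga}.

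\begin{thm}
Let $f$ be a regular function on a complex algebraic variety $U$, and let $\cF$
be a semisimple perverse sheaf on $U$ with complex coefficients. Endow the
nearby cycles $\psi_f\cF$ with the monodromy filtration attached to the logarithm
of the unipotent part of the monodromy. Then $\gr\psi_f\cF$ is semisimple.
\end{thm}

We need only the case when $U$ is smooth, $f$ is a submersion, and $\cF$ is the
intermediate extension of a semisimple local system on $\{f\not=0\}$. In this case
$\psi_f\cF$ is, up to a shift, a local system on $\{f=0\}$.

\subsection{Flat families}
Consider a finite set of hyperplanes $H=\Ker\ell_H$ in $\CC^d$, and operators
$A_H$ on a finite-dimensional space $S$. We call the family $\{A_H\}$ {\em flat}
if, for each subspace of codimension two, the sum of $A_H$ over the hyperplanes
containing this subspace commutes with each summand. This is the standard
criterion for the connections
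$$\nabla_{\hbar}:=d-\hbar\sum_HA_H\,d\log\ell_H,\qquad\hbar\in\CC,$$
on the complement of the hyperplanes to be flat. The next lemma is well known,
cf.~\cite{MT}.

\subsubsection{}\label{lemmon}
\begin{lem}
For small $\hbar\not=0$ the monodromy operators of $\nabla_{\hbar}$ generate the
same subalgebra of $\End S$ as the operators $A_H$.
\end{lem}
\begin{proof}
Let $R$ be the algebra generated by the $A_H$. The monodromy operators are
convergent series of iterated integrals, so they lie in $R$. The monodromy $g_H$
along a loop going once around $H$ satisfies
$(g_H-1)/(2\pi\sqrt{-1}\,\hbar)\to A_H$ as $\hbar\to 0$. Choose monomials in the
$A_H$ which form a basis of $R$. For small $\hbar$ the same monomials in these
approximations are linearly independent, so they span $R$.
\end{proof}

\subsubsection{}\label{proparr}
Let $Z$ be an intersection of some of the hyperplanes. Set
$A_Z:=\sum_{H\supset Z}A_H$. For a hyperplane $Z'$ of $Z$ set
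$B_{Z'}:=\sum_{H\cap Z=Z'}A_H$. Filter $S$ by the nilpotent part of $A_Z$.

\begin{prop}
Let $\{A_H\}$ be a flat family which acts on $S$ completely reducibly. Then the
operators $B_{Z'}$ commute with $A_Z$, and $\gr S$ is completely reducible over
the algebra generated by $A_Z$ and all $B_{Z'}$.
\end{prop}
\begin{proof}
Take a small $\hbar\not=0$. By Lemma~\ref{lemmon}, $\nabla_{\hbar}$ defines a
semisimple local system. Write $\CC^d=Z\oplus Z_1$ and consider the map
$(z,w,t)\mapsto z+tw$ from $Z\times Z_1\times\CC$ to $\CC^d$. Let $U$ be the open
set where $\ell_H(w)\not=0$ for $H\supset Z$ and $\ell_H(z+tw)\not=0$ for
$H\not\supset Z$. The pair $(z+tw,t)$ identifies $U\setminus\{t=0\}$ with the
product of the complement of the hyperplanes and $\CC^*$. So the pull-back of our
local system to $U\setminus\{t=0\}$ is semisimple.

The pull-back of $\nabla_{\hbar}$ is $d-\hbar(A_Z\,d\log t+\omega)$, where $\omega$
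is regular on $U$ and
$$\omega|_{t=0}=\sum_{H\supset Z}A_H\,d\log\ell_H(w)+
\sum_{Z'}B_{Z'}\,d\log\ell_{Z'}(z).$$
By flatness $A_Z$ commutes with this form, and thus with each $B_{Z'}$. Since
$\hbar$ is small, no two eigenvalues of $\hbar A_Z$ differ by a non-zero integer.
Hence the nearby cycles along $t=0$ are the local system of the connection
$d-\hbar\,\omega|_{t=0}$, with the monodromy $\exp(2\pi\sqrt{-1}\,\hbar A_Z)$,
see~\cite{De}. Their monodromy filtration is our filtration of $S$.

By Theorem~\ref{kash}, this connection defines a semisimple local system with
the fibre $\gr S$. The divisor $\{t=0\}$ is a product of open subsets
$Z^{\circ}\subset Z$ and $Z_1^{\circ}\subset Z_1$. The fundamental group of
$Z^{\circ}$ is normal in that of the product, so it acts on $\gr S$ completely
reducibly. By Lemma~\ref{lemmon}, so does the family $\{B_{Z'}\}$. Finally, $A_Z$
is diagonalizable on $\gr S$ and commutes with this family.
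\end{proof}

\subsection{The KZ connection}
Take a coordinate $z_a$ for each factor of
$L_1\otimes\ldots\otimes L_p\otimes E$, and a primitive $r$-th root of unity
$\zeta$. Following~\cite{E}, attach $A_a$ to the hyperplane $z_a=0$ and attach
$A^n_{ab}=A^{-n}_{ba}$ to the hyperplane $z_a=\zeta^nz_b$.

\subsubsection{}
This family is flat. Indeed, operators which act on disjoint sets of factors
commute, so there are two kinds of subspaces to check.

The subspace $z_a=\zeta^nz_b$, $z_b=\zeta^{n'}z_{b'}$ gives the operators
$A^n_{ab},A^{n'}_{bb'},A^{n+n'}_{ab'}$. They are obtained from
$\Omega_{ab},\Omega_{bb'},\Omega_{ab'}$ by the automorphism
$\theta^{n+n'}\otimes\theta^{n'}\otimes 1$, and the condition follows from the
invariance of $\Omega$.

For the subspace $z_a=z_b=0$ formula~(\ref{average}) gives
$$A_a+A_b+\sum_nA^n_{ab}=\tfrac r2\bigl(C^{\fk}_{0ab}-C^{\fk}_0\bigr),$$
where $C^{\fk}_{0ab}$ is the Casimir operator for the diagonal action of $\fk$ on
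the three factors. Each summand commutes with this action, and $C^{\fk}_0$ is a
scalar.

\subsubsection{}
Let $S$ be as in (i). Its socle with respect to the family~(\ref{residues}) is
$\Gamma$-stable, so this family acts on $S$ completely reducibly. Apply
Proposition~\ref{proparr} to $Z:=\{z_1=\ldots=z_p\}$, and denote the common value
of these coordinates by $z_*$. One has $A_Z=\sum_{l<l'}A^0_{ll'}$, so the
filtration of $S$ is the one defined by $N$. By~(\ref{fusion}), the operator
$B_{Z'}$ equals $A_*-A_Z$ for the hyperplane $z_*=0$, and equals $A^n_{*j}$ for the
hyperplane $z_*=\zeta^nz_j$. The remaining ones are $A_j$ and $A^n_{jj'}$ with
$j,j'\in J$.

Hence $\gr S$ is completely reducible over $A_Z$ and the generators of $\cB$ other
than $\Gamma$. We may omit $A_Z$, since it is diagonalizable on $\gr S$ and
commutes with these generators. Averaging a projection onto a $\cB$-submodule over
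$\Gamma$, we conclude that $\gr S$ is completely reducible over $\cB$. This
establishes (i).

\section{The idempotents $\varepsilon_s^c$}
In the case (HC) the dimension of $H_s(X)$ may grow with $s$. In this section we
construct elements of $\cB$ which cut out a space of constant dimension.
We use the identification~(\ref{ident}) throughout.

\subsection{Weight projections}\label{proj}
Let $j\in J$ and $y\in X\otimes E$. The positive root vectors of $\fk$ annihilate
$v_s$. In the coinvariants a negative root vector can be moved from $\tau_s$ to
$X\otimes E$. Therefore, as for the trigonometric KZ equation~\cite{EFK},
\begin{equation}\label{large}
\Omega^{\fk}_{0j}(v_s\otimes y)\equiv v_s\otimes\bigl(s(h_{\xi})_j+R_j\bigr)y,
\end{equation}
where $R_j$ does not depend on $s$ and involves only the action of $\fk$ on the
factors. Set
$$T:=\sum_{j\in J'}\bigl(\Omega^{\fk}_{0j}+\tfrac12C^{\fk}_j\bigr)+
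\sum_{j,j'\in J',\ j<j'}\Omega^{\fk}_{jj'}.$$
By~(\ref{average}), $T$ is given by an element of $\cB$. By~(\ref{large}), on the
finite-dimensional space $(X^c\otimes E)_{\nu}$ the operator $T/s$ tends to the
action of $h_{\xi}$ on $E'$.

For a weight $\beta$ of $E'$ let $P_s(\beta)$ be the spectral projection of $T/s$
corresponding to the eigenvalues close to $(\xi,\beta)$. On
$\bigoplus_{X\in\cX}H_s(X)$ it is a polynomial in $T$, so it is given by an element
of $\cB$. By the choice of $\xi$, on $(X^c\otimes E)_{\nu}$ it tends to the
projection $P(\beta)$ of the factor $E'$ onto $E'_{\beta}$. Set
$P_s:=P_s(\Lambda)$ and $P:=P(\Lambda)$.

\subsection{}\label{lemcut}
\begin{lem}
For each $c$ and all large $s$ there is an element $\varepsilon^c_s\in\cB$ which
acts on $H_s(X)$, for all $X\in\cX$, as the product of $P_s$ and the projection
onto $H_s(X^c)$.
\end{lem}
\begin{proof}
In the case (O) take $P_s$. In the case (HC) it suffices to show that
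$C^+_*P_s$ is given by an element of $\cB$. Indeed, the required operator is then a
polynomial in the commuting operators $C^+_*P_s$ and $P_s$.

Up to an additive constant, $2T$ is the Casimir operator of $\fk$ on
$\tau_s\otimes E'$. On the isotypic component with the highest weight $s\xi+\beta$
the operator $T$ equals $s(\xi,\beta)+O(1)$. So, for large $s$, $P_s(\beta)$ is
induced by the projection onto this component. Since $\dim E'_{\Lambda}=1$, the
component for $\beta=\Lambda$ is an irreducible module $\tau'$.

Let $U_2\subset\cU(\fk)$ be the subspace of elements of degree at most two. Set
$$K_s:=(U_2\otimes\End\tau')^{\fk}=\Hom_{\fk}(\tau',U_2\otimes\tau').$$
The standard bound for tensor product multiplicities gives
$\dim K_s\leq\dim U_2^{\ft}$. For each positive root $\alpha$ of $\fk$ choose
$j(\alpha)\in J'$ with $(\Lambda_{j(\alpha)},\alpha)\not=0$. The operators
\begin{equation}\label{list}
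P_s,\quad a_j:=P_s\Omega^{\fk}_{*j}P_s,\quad a_ja_{j'},\quad
b_{\alpha}:=P_s\Omega^{\fk}_{*j(\alpha)}P_s(\Lambda-\alpha)
\Omega^{\fk}_{*j(\alpha)}P_s,
\end{equation}
where $j,j'\in J'$, come from elements of $K_s$ (with $U_2$ acting on the factor
$*$). They are also given by elements of $\cB$.

Let us show that these elements span $K_s$. Take a finite-dimensional semisimple
$\fk$-module $X_0$ such that $U_2\to\End X_0$ is injective. For large $s$ the space
$K_s$ acts on
$$H_0(\fk\cap\fn_-,\ \tau_s\otimes X_0\otimes E')\cong X_0\otimes E',$$
and~\ref{proj} applies to this space as well. As $s\to\infty$, the operator $a_j$
tends to $h_j\otimes P$, where $h_j\in\ft$ corresponds to $\Lambda_j|_{\ft}$. The
operator $b_{\alpha}$ tends to a non-zero multiple of
$x_{-\alpha}x_{\alpha}\otimes P$. The elements
$1,h_j,h_jh_{j'},x_{-\alpha}x_{\alpha}$ span $U_2^{\ft}$. So for large $s$ the
list~(\ref{list}) contains $\dim U_2^{\ft}$ linearly independent elements of $K_s$,
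and thus spans $K_s$. Since $C^+\otimes 1\in K_s$, the assertion follows.
\end{proof}

\section{Steps (ii), (iii)}
\subsection{Choice of $E''$ and $\nu$}\label{choice}
Let $\pi$ be given by $F$ and $c$. Fix a weight $\mu_0$ of $Y$. By~\ref{parity} we
may assume that each $\mu\in F$ has the form
$$\mu=\mu_0+\sum_{i\in I_0}n_i(\mu)\ol{\alpha}_i,\qquad n_i(\mu)\in\ZZ.$$

We call the elements $e_i,f_i$ ($i\in I$) and $h\in\fh$ {\em letters}.
By~\ref{parity} and the Jacobson density theorem, $\End\pi Y$ is spanned by the
operators $\pi_{\mu'}w\pi_{\mu}$, where $w$ is a word of weight $\mu'-\mu$ in the
letters of the $p$ copies of $\fg$. The image of $U_{\pi}$ in
$\End\bigoplus_{X\in\cX}\pi X$ is generated by similar operators, where $w$ is a word
in the letters of $\fg$. Both algebras are finite-dimensional, so it is enough to
use the words of length at most some $D$.

Choose $c'\geq c$ such that the words of length at most $D$, of either kind, map
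$X^c$ to $X^{c'}$. This is possible, since in the case (HC) only finitely many
$[\fk,\fk]$-types occur in $\fg^{\otimes n}\otimes X^c$ for $n\leq D$. Choose an
integer $M\geq D+\max|n_i(\mu)|$.

For each $i\in I_0$ let $V(i)$ be one of the modules $V_j$ with
$(\Lambda_j,\alpha_i)\not=0$. Let $u_i$ be its highest vector and set
$u'_i:=f_iu_i$. Each of these two vectors spans an $\fh$-weight space, and $e_iu_i'$
is a non-zero multiple of $u_i$. Set
$$E'':=\bigotimes_{i\in I_0}V(i)^{\otimes 2M},\qquad
\sigma_{\mu}:=\bigotimes_{i\in I_0}
(u'_i)^{\otimes(M+n_i(\mu))}\otimes u_i^{\otimes(M-n_i(\mu))}\in E''.$$
The sum of $\mu$ and the weight of $\sigma_{\mu}$ does not depend on $\mu$. Define
$\nu$ by the condition that this sum is $\nu-\Lambda$.

\subsection{The limit algebras}
Set $\varepsilon_s:=\varepsilon_s^{c'}$. The elements of
$\varepsilon_s\cB\varepsilon_s$ act on the space
$\bigoplus_{X\in\cX}(X^{c'}\otimes E)_{\nu}$, which is finite-dimensional and does
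not depend on $s$. Let $\cB_{\infty}$ be the algebra of limits of the convergent
sequences $b_s\in\varepsilon_s\cB\varepsilon_s$. In the same way
$\varepsilon_s\cA_s\varepsilon_s$ gives an algebra $\cA_{\infty}$ acting on
$(Y^{c'}\otimes E)_{\nu}$; it contains the image of $\cB_{\infty}$. Both algebras
have the unit $P$. So we view them as acting on the spaces
$(X^{c'}\otimes E'')_{\nu-\Lambda}$. In the next lemma each operator on $X$ is
followed by the projection onto $X^{c'}$.

\subsubsection{}\label{lemlim}
\begin{lem}
The algebra $\cB_{\infty}$ contains:

(a) the elements of $\Gamma$ and the projection onto $X^c$;

(b) the action of any $h\in\fh$ on $X$, or on any one factor of $E''$;

(c) for each factor $V(i)$ and each $i'$ in the $\theta$-orbit of $i$, the operators
$e_{i'}\otimes\phi$ and $f_{i'}\otimes\phi'$ on $X\otimes V(i)$. Here
$\phi u_i=u'_i$, $\phi'u'_i=u_i$, and $\phi,\phi'$ annihilate all other
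$\fh$-weight spaces.

The algebra $\cA_{\infty}$ contains, in addition, the operators (b), (c) with the
letter acting on any one factor $L_l$ of $Y$.
\end{lem}
\begin{proof}
Part (a) follows from Lemma~\ref{lemcut}. The operators $A^n_{ab}$ do not involve
$\tau_s$. Hence $\varepsilon_sA^n_{ab}\varepsilon_s$ tends to $PA^n_{ab}P$, followed
by the projection onto $X^{c'}$.

Let $j\in J'$ and $a\not\in J'$. Since no root vanishes on $\ft$, only the part of
$\Omega$ lying in $\fh\otimes\fh$ contributes to $PA^0_{aj}P$. This gives the action
of $h_{\Lambda_j}$ on the factor $a$. The weights $\Lambda_j$ span $\fh^*$, whence (b).

By (b), $\cB_{\infty}$ contains the projections onto the $\fh$-weight spaces of each
factor of $E''$. Let $j$ be the index of a factor $V(i)$. The component of
$A^n_{*j}$ which takes $u_i$ to $u_i'$ is a non-zero multiple of
$\theta^n(e_i)\otimes\phi$. The component which takes $u_i'$ to $u_i$ is a non-zero
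multiple of $\theta^n(f_i)\otimes\phi'$. This gives (c). For $\cA_{\infty}$ use
$A^n_{lj}$ instead of $A^n_{*j}$.
\end{proof}

\subsection{}
Identify $\pi X$ with the subspace
$\bigoplus_{\mu\in F}X^c_{\mu}\otimes\sigma_{\mu}$ of
$(X^{c'}\otimes E'')_{\nu-\Lambda}$. By Lemma~\ref{lemlim} (a), (b), the projection
onto each summand lies in $\cB_{\infty}$. Let $e$ be the sum of these projections.

\subsubsection{}\label{words}
Let $w$ be a word of weight $\mu'-\mu$ and of length at most $D$. Start from
$X^c_{\mu}\otimes\sigma_{\mu}$ and apply the letters of $w$ one after another, using
Lemma~\ref{lemlim}. With a letter $e_{i'}$ we turn one vector $u_i$ into $u'_i$, and
with a letter $f_{i'}$ we turn one vector $u'_i$ into $u_i$. By the choice of $M$
such a vector is always available. By the choice of $c'$ the intermediate
projections onto $X^{c'}$ have no effect.

Since the $\ol{\alpha}_i$ are linearly independent, the number of the vectors $u'_i$
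at the end is $M+n_i(\mu')$. So an element of $\Gamma$ takes the resulting vector of
$E''$ to $\pm\sigma_{\mu'}$. Finally, project onto $X^c$. The composition equals
$\pm\pi_{\mu'}w\pi_{\mu}$; the sign is constant, since the parity of a vector of $X$
is determined by its weight.

By the choice of $D$ we conclude that $e\cA_{\infty}e=\End\pi Y$, and that
$e\cB_{\infty}e$ contains the image of $U_{\pi}$.

\subsubsection{}
Write $e=\lim b_s$ with $b_s\in\varepsilon_s\cB\varepsilon_s$. Let $e_s$ be the
spectral projection of $b_s$ corresponding to the eigenvalues close to $1$. It is a
polynomial in $b_s$ without constant term, and $e_s\to e$. For large $s$ the operator
$e$ gives isomorphisms $e_sH_s(X)\to\pi X$ for all $X\in\cX$. If $a_s\to a$, then
under these isomorphisms $e_sa_se_s$ tends to $eae$. Now (ii) and (iii) follow
from~\ref{words}. This completes the proof of the theorem.

\section{Corollaries}\label{sectcor}
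Let $Y$ be as in the theorem. By~\ref{propW}, the conclusion of the theorem holds for
each direct summand of $Y$. Examples of such summands are the translations of an
irreducible module, and the symmetric and exterior powers of an irreducible highest
weight module.

\subsection{Loewy length}
The Loewy length of a module is the minimal length of a filtration with completely
reducible factors.

\subsubsection{}\label{corloewy}
\begin{cor}
Let $X\not=0$ be a direct summand of $Y$.

(i) $X$ is completely reducible if and only if $C$ is diagonalizable on $X$.

(ii) Suppose that the largest Jordan block of $C$ on $X$ has size $a+1$. Then the
Loewy length of $X$ lies between $a+1$ and $2a+1$, and $N^aX$ is completely
reducible. If $a=1$, then $\Ker N/\im N$ is completely reducible.
\end{cor}
\begin{proof}
The operator $C$ is a scalar on an irreducible admissible module, so $N$ vanishes on
each completely reducible subquotient of $X$. This gives the necessity in (i) and the
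lower bound in (ii). The rest follows from the theorem. Indeed, $W_aX=X$,
$W_{-a}X=N^aX$ and $W_{-a-1}X=0$, and for $a=1$ one has $W_0X=\Ker N$.
\end{proof}

\subsection{Restriction to a Levi subalgebra}
Consider the case (O). For $I'\subset I$ let $\fl$ be the subalgebra generated by
$\fh$ and $e_i,f_i$, $i\in I'$. Let $C^{\fl}$ be its Casimir operator, defined with the
same Weyl vector $\rho$ as $C$. Denote by $\gr^{\fl}$ the associated graded module for
the monodromy filtration of $C^{\fl}$.

\subsubsection{}
\begin{cor}
For an irreducible highest weight $\fg$-module $L$ the $\fl$-module $\gr^{\fl}L$ is
completely reducible. In particular, $L$ is completely reducible over $\fl$ if and
only if $C^{\fl}$ is diagonalizable on $L$.
\end{cor}
\begin{proof}
Write $L=\bigoplus L_{[\gamma]}$ according to the classes $[\gamma]$ of weights modulo
$\sum_{i\in I'}\ZZ\alpha_i$. Let $\Ind$ be the induction from $\fl+\fn_+$ to $\fg$.
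Each $\chi\in\fh^*$ orthogonal to the $\alpha_i$, $i\in I'$, defines a one-dimensional
$\fl$-module $\CC_{\chi}$. The module $L\otimes\Ind\CC_{\chi}$ has an increasing
filtration with the factors $\Ind(L_{[\gamma]}\otimes\CC_{\chi})$. On such a factor $C$
is induced by the endomorphism $C^{\fl}+2(\chi,\gamma)+(\chi,\chi+2\rho)$ of
$L_{[\gamma]}$.

Take $\chi$ outside a suitable countable union of hyperplanes. Then the action of $C$
shows that $\Ind\CC_{\chi}$ is irreducible. Moreover, distinct factors have no common
eigenvalues of $C$, so they are direct summands. By the theorem and the exactness of
$\Ind$, the module $\Ind(\gr^{\fl}L_{[\gamma]}\otimes\CC_{\chi})$ is completely
reducible. So for an $\fl$-submodule $X\subset\gr^{\fl}L_{[\gamma]}$ the submodule
$\Ind(X\otimes\CC_{\chi})$ has a complement. The part of this complement with the
weights in $[\gamma+\chi]$ gives a complement to $X$.
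\end{proof}

\subsection{Affine case}
Let $\fg$ be the non-twisted affinization of a basic simple Lie superalgebra other
than $\mathfrak{psl}(n|n)$. Let $L,L'$ be irreducible highest weight modules of levels
$k,k'$, where $k,k',k+k'$ differ from $-h^{\vee}$. On a module of level $k$ one has
$C=2(k+h^{\vee})(d+\mathsf L_0)$, where $d$ is the derivation and $\mathsf L_0$ is the
Sugawara operator, cf.~\cite{K2}, Chapter~12. Hence the coset operator
$\mathsf L_0\otimes 1+1\otimes\mathsf L_0-\mathsf L_0$ on $L\otimes L'$ differs by a
constant from a non-zero multiple of $C$. By Corollary~\ref{corloewy}, the module
$L\otimes L'$ is completely reducible if and only if this coset operator is
diagonalizable. No integrability or admissibility of the weights is needed.

\end{document}
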